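# A Matsushima theorem for polarised threefolds of Fano type, and its failure for general threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a klt threefold of Fano type that is K-polystable for some ample $\mathbb Q$-divisor has reductive automorphism group. The same holds for every normal polarised surface. It fails for smooth polarised threefolds in general: we construct a K-polystable one with connected automorphism group $\mathbb G_a\rtimes\mathbb G_m$.

## 1. Introduction

Let $(X,L)$ be a normal polarised variety. If $X$ is smooth and $c_1(L)$ contains a Kähler metric of constant scalar curvature, then $\operatorname{Aut}(X,L)$ is reductive by the theorem of Matsushima and Lichnerowicz. K-polystability has been expected to give the same conclusion.

For Fano varieties with $L=-K_X$, this is a theorem of Alper, Blum, Halpern-Leistner and Xu [ABHX]. For other polarisations, Codogni and Dervan [CD] proposed to destabilise by a filtration attached to the unipotent radical. Recently, Abban, Cascini and Cheltsov [ACC] proved reductivity for all K-polystable polarised smooth Fano threefolds, by going through the Iskovskikh–Mori–Mukai classification. The Yau–Tian–Donaldson correspondences in [BJ25, DZ, Tr] do not settle the question, since they assume stronger stability conditions; compare Liu's fivefold [Liu].

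Recall that $X$ is *of Fano type* if there is a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample.

**Main Theorem.** *Let $L$ be an ample $\mathbb Q$-divisor on a klt threefold $X$ of Fano type. Then K-polystability of $(X,L)$ forces $\operatorname{Aut}(X)$ to be reductive.*

This extends [ACC] from 105 families to an unbounded class, which contains all klt Fano and weak Fano threefolds. The proof uses no classification. One would like to drop the Fano type hypothesis as well. This is possible in dimension two, but not in dimension three.

**Theorem 1.**

(a) *If $(X,L)$ is a K-polystable normal polarised surface, then $\operatorname{Aut}(X,L)$ is reductive.*

(b) *There is a K-polystable smooth polarised threefold $(X,L)$ with $\operatorname{Aut}^0(X)\simeq\mathbb G_a\rtimes\mathbb G_m$.*

We do not know whether the Main Theorem holds for Fano varieties of dimension at least four.

### Structure of the proof

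**(1) The weight filtration.** A $\mathbb G_a$-action on $X$ gives an $\mathrm{SL}_2$-equivariant family over $\mathbb A^2\setminus0$. Reductivity follows if all such families extend over the origin. This is a variant of the S-completeness argument of [ABHX]. It is explained in Section 2, where we also prove Theorem 1(a).

**(2) Adjoint perturbation.** In Section 3 we show, in every dimension, that K-semistability of $L$ makes the family extend for the polarisations $L+\varepsilon K_X$ with small $\varepsilon>0$.

**(3) Passing to the limit.** In Section 4 we let $\varepsilon\to0$, using that the quotient surface has big anticanonical class.

**(4) The counterexample.** In Section 5 a non-torsion line bundle of degree zero obstructs this limit, as in the classical examples of Zariski and Rees.

We work over $\mathbb C$ and define K-polystability by normal test configurations, as in [ACC]. We use the following results.

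* **[BHJ].** Normalisation does not increase $\mathrm{DF}$, and decreases it strictly unless the total space is regular in codimension one. For normal test configurations, the non-Archimedean Mabuchi functional satisfies $M^{\rm NA}\leqslant\mathrm{DF}$, with equality exactly when the central fibre is reduced. K-semistability is equivalent to $M^{\rm NA}\geqslant0$.
* **[BCHM].** The relative log canonical ring of a klt pair of relative general type is finitely generated, and its Proj underlies a klt pair. On a variety underlying a klt pair, every Weil divisor becomes $\mathbb Q$-Cartier and relatively ample on a small modification.
* **[Bir].** For a nef $\mathbb Q$-Cartier divisor $N$ on a projective scheme, there is a subscheme $Z$ such that $N$ is semiample if $N|_Z$ is. Its support is the *null locus*, the union of the positive-dimensional subvarieties on which $N$ is not big.
* **[TVV].** A smooth projective rational surface with big anticanonical class has finitely generated Cox ring.
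* **[Tel, HL].** If $T=\mathbb G_m$ acts on a smooth variety $V$ that is projective over an affine variety, then $H^i(V,\mathcal O)^T=H^i(V/\!/T,\mathcal O)$ for every non-empty GIT quotient.

## 2. The weight filtration

### 2.1. Notation

For an ample $\mathbb Q$-divisor $N$, put $R(N)=\bigoplus H^0(X,kN)$, with $k$ sufficiently divisible. We regard a filtration as a function $F$ on non-zero sections. Filtrations are multiplicative and linearly bounded. We write $S(F)$ for the limit of the average jumping number in degree $k$, divided by $k$. It is also the limit of $S$ on the finitely generated approximations of $F$ [BlJ].

Valuations $v$ on $X$ are divisorial or trivial, and $A(v)$ is the log discrepancy. Put
$$\varphi_{F,k}(v)=\max_{0\ne s\in H^0(kN)}\frac{F(s)-v(s)}k,\qquad \varphi_F=\sup_k\varphi_{F,k}.$$
A component $E$ of the central fibre $\{t=0\}$ of a normal test configuration defines the valuation $v_E=\operatorname{ord}_E/\operatorname{ord}_E(t)$ on $X$. The filtration of a semiample normal test configuration is
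$$F(s)=\big\lfloor\min_E\big(v_E(s)+k\varphi_F(v_E)\big)\big\rfloor.$$

### 2.2. The family over the punctured plane

Let $G=\mathrm{SL}_2$, with diagonal torus $T$ and upper unitriangular subgroup $U$. Let $U\simeq\mathbb G_a$ act non-trivially on $X$, with vector field $D$. Every line bundle on $X$ has a unique $U$-linearisation. Put
$$\mathcal X^\circ=G\times^UX\longrightarrow G/U=\mathbb A^2\setminus0,\qquad\mathcal R(N)=\bigoplus_kH^0(\mathcal X^\circ,kN).$$

The $U$-module $H^0(X,kN)$ extends to a $G$-module. So $\mathcal R(N)_k\simeq H^0(X,kN)\otimes\mathbb C[\mathbb A^2]$ is free. Its restriction to the $U$-fixed line $\mathbb A^1\subset\mathbb A^2$, with coordinate $t$, is $\bigoplus_\lambda t^{-\lambda}W^\lambda$, where
$$W^\lambda=\sum_{b-a\geqslant\lambda}\ker D^{a+1}\cap\operatorname{im}D^b$$
is the sum of the weight spaces of weight at least $\lambda$. This is the Jacobson–Morozov filtration of $D$, and we denote it by $h$.

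The filtration $h$ is multiplicative, and its total weight is zero in each degree. Also $|h|\leqslant kN\cdot\gamma$, where $\gamma$ is the closure of a general orbit. Over $\mathbb A^1\setminus0$ the family is $X\times T$, and $U$ acts on it by the vector field $t^{-2}D$.

**Lemma 2.** *If $U$ lies in the unipotent radical of $\operatorname{Aut}(X,L)$ and $\mathcal R(L)$ is finitely generated, then $(X,L)$ is not K-polystable.*

*Proof.* The family $\operatorname{Proj}\mathcal R(L)$ is flat over $\mathbb A^2$. It restricts to a test configuration $\mathcal T$ with $\mathrm{DF}=0$, and $G$ acts on the central fibre $X_0$.

Suppose that $(X,L)$ is K-polystable. Then $\mathcal T$ is regular in codimension one and its normalisation is a product. So $X$ is the normalisation of $(X_0)_{\rm red}$, and $G$ acts on $(X,L)$. The generator of $U$ in this action is a limit of multiples of conjugates of $D$, so it lies in the Lie algebra of the unipotent radical. As $\mathfrak{sl}_2$ is simple, $G$ acts trivially. Hence the product configuration is trivial. But then $t^{-2}D$ has a pole on it, which is absurd. ∎

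### 2.3. Surfaces

*Proof of Theorem 1(a).* By Lemma 2, it suffices to show that $\mathcal R(L)$ is always finitely generated. Choose an equivariant resolution $\widetilde X$ on which the orbits define a ruling. Let $S$ be the section formed by their points at infinity, and put $\ell=L\cdot\gamma$. By Frobenius reciprocity, the highest weight vectors of weight $m$ in $\mathcal R(L)_k$ form the space
$$\ker D^{m+1}=H^0\big(\widetilde X,kL-(k\ell-m)_+S\big).$$
Since $\mathcal R(L)$ is spanned by $G$-translates of these vectors, it suffices to show that they form a finitely generated ring.

Consider the Zariski decompositions $L-uS=P_u+N_u$ for $0\leqslant u\leqslant\ell$. The sections of multiples of $L-\ell S$ are the invariant ones. So $P_\ell$ is the pullback of an ample divisor on the base of the ruling, and $N_\ell$ is vertical. Then $N_u\leqslant\frac u\ell N_\ell$ is vertical, and it is rational piecewise linear in $u$.

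For rational $0<u<\ell$, the divisor $P_u$ is big, and it exceeds $(1-\frac u\ell)L+\frac u\ell P_\ell$ by an effective vertical divisor. So its null curves are vertical. Every vertical subscheme $Z$ has $H^1(\mathcal O_Z)=0$, so $P_u$ is semiample by [Bir]. Finite generation follows. ∎

## 3. Adjoint perturbation

In this section $X$ is klt of dimension $n$, the divisor $L$ is Cartier, and $(X,L)$ is K-semistable. Put $L_\varepsilon=L+\varepsilon K_X$. Fix $\varepsilon_0>0$ and $B$ such that $L_\varepsilon$ is ample and $|h|\leqslant Bk$ on $R(L_\varepsilon)$ for $|\varepsilon|\leqslant2\varepsilon_0$.

Write $\varphi_{N,k}$ and $\varphi_N$ for the functions attached to $h$ on $R(N)$, and put $\varphi_\varepsilon=\varphi_{L_\varepsilon}$. Then $|\varphi_\varepsilon|\leqslant B$, and $\varphi_\varepsilon$ is concave in $\varepsilon$.

### 3.1. Two inequalities

Given $N$ and a divisible $j$, embed $X\times T$ in the projective bundle of $\mathcal R(N)_j|_{\mathbb A^1}$. Let $\widetilde{\mathcal T}$ be a $TU$-equivariant log resolution of the closure, and put
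$$\mathcal Z_{N,j}=G\times^{TU}\widetilde{\mathcal T}\longrightarrow\operatorname{Bl}_0\mathbb A^2.$$
On this smooth variety, $\mathcal R(N)_j$ generates a line bundle $j\mathcal N$.

The next lemma is an algebraic form of Berndtsson's positivity of direct images.

**Lemma 3.** *Let $N$ be ample with $K_X+N$ Cartier, and let $0\neq s\in H^0(K_X+N)$. Then*
$$h(s)\geqslant\inf_v\big(v(s)+A(v)+\varphi_{N,j}(v)\big).$$

*Proof.* Let $\lambda$ be the round-up of the infimum, and let $\mathcal Z=\mathcal Z_{N,j}$. Represent $K_{\mathcal Z}+\mathcal N$ by the closure of a Cartier divisor $K_X+N$ on $\mathcal X^\circ$, plus divisors that are exceptional or lie over the origin.

We have $v_E(s)+A(v_E)+\varphi_{N,j}(v_E)-\lambda+1>0$ for all components $E$ of $\widetilde{\mathcal T}_0$. Since $X$ is klt, this says that $t^{-\lambda}s\,dt$ is a section of $K_{\widetilde{\mathcal T}}+\lceil\mathcal N\rceil$. By Kawamata–Viehweg vanishing over $\mathbb A^2$, it lifts to a section of $K_{\mathcal Z}+\widetilde{\mathcal T}+\lceil\mathcal N\rceil$. Hence $t^{-\lambda}s$ extends to $\mathcal X^\circ$, so $h(s)\geqslant\lambda$. ∎

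We use K-semistability through the following lemma. For related approximation results, see [DZ, Tr].

**Lemma 4.** *Let $0<\delta<\varepsilon_0$ be rational, and let $F\leqslant h$ be a finitely generated filtration of $R(L_{-\delta})$ with $|F|\leqslant B'k$. Then there is a filtration $F^+\leqslant h$ of $R(L)$ with*
$$\varphi_{F^+}\leqslant\varphi_F+\delta A,\qquad S(F^+)\geqslant S(F)-C\delta^2,$$
*where $C$ is independent of $\delta$ and depends on $F$ only through $B'$.*

*Proof.* To construct $F^+$, we temporarily shift $F$ so that $F\geqslant k$. Realise $F$ by a semiample and big divisor $\mathcal N$ on an snc test configuration $\mathcal T\to\mathbb P^1$ dominating $X\times\mathbb P^1$. Let $\Theta$ be the sum of $\mathcal T_{0,\rm red}$ and the horizontal exceptional divisors, the latter with coefficients slightly less than $1$. Put
$$K^{\log}=K_{\mathcal T/\mathbb P^1}+\Theta-\mathcal T_0.$$
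For $0\leqslant x\leqslant2\varepsilon_0$, the sections of $\mathcal N+xK^{\log}$ define a filtration $F_x$ of $R(L_{x-\delta})$, and $F_0\geqslant F$. Since $(\mathcal T,\Theta)$ is log canonical, $\varphi_{F_x}\leqslant\varphi_F+xA$. Moreover, $1\leqslant S(F_x)\leqslant2B'+2$ and
$$\operatorname{vol}(\mathcal N+xK^{\log})=(n+1)L_{x-\delta}^n\,S(F_x).$$
By log-concavity of the volume, $\log S(F_x)-C_1x^2$ is concave for a constant $C_1=C_1(X,L)$.

Up to a multiple of a fibre, $K^{\log}+\mathcal N/\delta$ is the log canonical divisor of a klt pair. By [BCHM], $\mathcal N+\delta K^{\log}$ has a relative ample model $(\mathcal T',\mathcal L')$, which is a normal test configuration for $(X,L)$. By [BFJ], the derivative of the volume at $x=\delta$ is $(n+1)\mathcal L'^n\cdot K^{\log}_{\mathcal T'}$. So the derivative of $S(F_x)$ there is $M^{\rm NA}(\mathcal T',\mathcal L')\geqslant0$. Concavity now gives $S(F_\delta)\geqslant S(F_0)-C\delta^2$. Let $F^+$ be $F_\delta$, shifted back.

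It remains to show that $F^+\leqslant h$. Fix $k>1/\delta$, and let $kc$ be the maximum of $F^+-h$ in degree $k$. Then $\varphi_{L,k}\geqslant\varphi_{F^+,k}-c$. Put
$$N=kL-K_X=(k-\tfrac1\delta)L+\tfrac1\delta L_{-\delta}.$$
For divisible $j$ we have
$$A+\varphi_{N,j}\geqslant(k-\tfrac1\delta)\varphi_{L,k}+\tfrac1\delta(\varphi_F+\delta A)\geqslant k\varphi_{F^+,k}-(k-\tfrac1\delta)c.$$
Lemma 3 gives $kc\leqslant(k-\frac1\delta)c$, so $c\leqslant0$. ∎

**Proposition 5.** *One has $\varphi_\varepsilon\leqslant\varphi_0+\varepsilon A$ for $0<\varepsilon<\varepsilon_0$.*

*Proof.* Fix $v$, and put
$$\Lambda(N,c)=-N^n\,S\big(\min(h,v+ck)\big)=\lim_k\frac{n!}{k^{n+1}}\sum_\lambda\dim\frac{W^\lambda}{W^\lambda\cap\{v\geqslant\lambda-ck\}}.$$
This function is homogeneous of degree $n+1$, and is Lipschitz and non-increasing in $c$. It vanishes at $c=\varphi_N(v)$ and is positive for $c\ll0$. Multiplying by powers of a section that nearly computes $\varphi_{N'}(v)$, we see that
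$$\Lambda(N,c)\leqslant\Lambda\big(N+N',c+\varphi_{N'}(v)\big).\tag{1}$$

Apply Lemma 4 to the approximations of $\min(h,v+(c-\delta A(v))k)$ on $R(L_{-\delta})$. The resulting filtrations are at most $\min(h,v+ck)$. So
$$\Lambda(L,c)\leqslant(1+C_2\delta)\,\Lambda(L_{-\delta},c-\delta A(v))+O(\delta^2),$$
with $C_2$ independent of $c$. Now use (1) with $N'=\frac\delta\varepsilon L_\varepsilon$, noting that $L_{-\delta}+N'=(1+\frac\delta\varepsilon)L$. We get
$$\Lambda(L,c)\leqslant(1+C_3\delta)\,\Lambda\Big(L,\;c+\delta\,\frac{\varphi_\varepsilon(v)-c-\varepsilon A(v)}{\varepsilon+\delta}\Big)+O(\delta^2).$$
If the assertion fails at $v$, the fraction is bounded below by a positive constant for $c\leqslant\varphi_0(v)$. Letting $\delta\to0$, we find that $e^{C_4c}\Lambda(L,c)$ is non-decreasing on this half-line, for some $C_4$. But it is positive for $c\ll0$ and vanishes at the right endpoint. This is a contradiction. ∎

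### 3.2. The perturbed families

**Proposition 6.** *For rational $0<\varepsilon<\varepsilon_0$, the ring $\mathcal R(L_\varepsilon)$ is finitely generated, and $\mathcal X_\varepsilon=\operatorname{Proj}\mathcal R(L_\varepsilon)$ underlies a klt pair.*

*Proof.* Let $E_0$ denote the pullback of the exceptional curve of $\operatorname{Bl}_0\mathbb A^2$. Fix one model $\mathcal Z_{L,j_0}$. As $h$ is linearly bounded, $\mathcal R(L)$ is the section ring of $\mathcal M=\mathcal N+cE_0$ on it, for $c\gg0$. By [Laz, Theorem 11.2.21], applied over $\mathbb A^2$, there is an effective divisor $\Gamma$ with
$$\mathcal J(\|j\mathcal M\|)(-\Gamma)\subset\mathfrak b(|j\mathcal M|)$$
for all divisible $j$.

Let $E$ be a component of $\widetilde{\mathcal T}_0\subset\mathcal Z_{L,j}$. Evaluate this inclusion along $G\times^{TU}E$, normalised to have value one on $E_0$. The order of the multiplier ideal is at most $j$ times the asymptotic order of $\mathcal M$. The order of $\Gamma$ is at most a constant times the log discrepancy. So, at $v_E$,
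$$\varphi_0\leqslant\varphi_{L,j}+C(1+A)/j,$$
with $C$ independent of $j$ and $E$. Take $\eta>0$ small and then $j$ large. Proposition 5 gives, at every $v_E$,
$$\varphi_\varepsilon\leqslant(1-\eta)(\varphi_0+\varepsilon A)+\eta B\leqslant\varphi_{L,j}+\varepsilon A+\varepsilon.\tag{2}$$

Define $\Theta$ on $\widetilde{\mathcal T}$ as in Lemma 4, and extend it equivariantly to $\mathcal Z=\mathcal Z_{L,j}$. For small $\eta'>0$, the divisor
$$\mathcal K=K_{\mathcal Z}+\Theta-\eta'E_0+\mathcal N/\varepsilon$$
is the log canonical divisor of a klt pair, and the section ring of $\varepsilon\mathcal K$ lies in $\mathcal R(L_\varepsilon)$. The canonical divisor of $\operatorname{Bl}_0\mathbb A^2$ is the exceptional curve, so
$$\varepsilon\mathcal K|_{\widetilde{\mathcal T}}=\mathcal N+\varepsilon K^{\log}+(2-\eta')\varepsilon\widetilde{\mathcal T}_0.$$
By (2), every element of $\mathcal R(L_\varepsilon)_k$ restricts to a regular section of $k$ times this divisor. By $G$-equivariance, the two rings are equal. Now apply [BCHM]. ∎

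Thus $\mathcal X_\varepsilon$ is Cohen–Macaulay, flat over $\mathbb A^2$, and contains $\mathcal X^\circ$ with complement $X_0$ of codimension two. Let $\mathcal L$ be the Weil divisor extending $L$. Put $K=K_{\mathcal X_\varepsilon}$ and $\mathcal L_x=\mathcal L+xK$.

Call $\varepsilon$ *general* if $K$ is $\mathbb Q$-Cartier. General values are dense, because the small $K$-ample modification of $\mathcal X_\varepsilon$ is $\mathcal X_{\varepsilon'}$ for $\varepsilon'$ slightly larger than $\varepsilon$. For general $\varepsilon$, let $\mathcal T$ be the restriction of $\mathcal X_\varepsilon$ to $\mathbb A^1$.

**Lemma 7.** *The variety $\mathcal T$ is normal and $(\mathcal T,X_0)$ is log canonical. The valuation $v$ of each component of $X_0$ is $\mathbb Z$-valued, and $\varphi_x(v)=\varphi_0(v)+xA(v)$ for $0\leqslant x\leqslant\varepsilon$. The set $\Sigma$ of these valuations, taken over all general $\varepsilon$, is finite.*

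*Proof.* For $x$ near $\varepsilon$, the filtration $h$ on $R(L_x)$ is that of $(\mathcal T,\mathcal L_x)$. So $\varphi_x$ is affine in $x$ there, with some slope $\theta$. By adjunction, $A-\theta$ is the log discrepancy function of $(\mathcal T^\nu,\operatorname{Diff}+\mathcal T^\nu_0)$ on $T$-invariant valuations with value one on $t$. Proposition 5 and concavity give $\theta\leqslant A$. Hence this pair is log canonical, the different vanishes, and $X_0$ is generically reduced. As $\mathcal T$ is Cohen–Macaulay, it is normal.

On a component of $X_0$ we have $\theta=A$, which gives the formula for $\varphi_x(v)$. Moreover, $A(v)\leqslant2B/\varepsilon_0$ by concavity, and $\varphi_0(v)\in\mathbb Z$ because $\mathcal L$ is an integral divisor.

Suppose that $\Sigma$ is infinite. Then it contains distinct $v_1,v_2,\ldots$ with the same values of $A$ and $\varphi_0$. Regard them as divisors over $\widetilde X\times\mathbb A^1$, where $\widetilde X$ is a resolution. They have bounded log discrepancies, and $t$ has order one along each of them.

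Pass to a subsequence such that the centres of every infinite subfamily are dense in one irreducible variety $Z$. If $Z$ is not a divisor, remove its singular locus, discard finitely many $v_i$, blow up $Z$, and repeat. Each blow-up lowers the log discrepancies by at least one, so eventually $Z$ is a divisor. After discarding finitely many more $v_i$, every section $s$ satisfies $v_i(s)\geqslant v_Z(s)$ for all $i$, with equality for almost all $i$. In particular, $v_i(s)\leqslant v_1(s)$ for some $i\ne1$.

Choose $\varepsilon$ for which $v_1$ is a component of $X_0$. Choose $s\in R(L_\varepsilon)$ such that $t^{-h(s)}s$ is non-zero on this component, but vanishes on the other components and on $\operatorname{Sing}X_0$. Then
$$h(s)\leqslant v_i(s)+k\varphi_\varepsilon(v_i)\leqslant v_1(s)+k(\varphi_0+\varepsilon A)(v_1)=h(s).$$
So $\theta(v_i)=A(v_i)$, and $v_i$ is a log canonical place of $(\mathcal T,X_0)$ centred where $t^{-h(s)}s\neq0$. The only such place is $v_1$, a contradiction. ∎

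## 4. Threefolds of Fano type

Now suppose in addition that $X$ is a threefold of Fano type. Then $\operatorname{Aut}^0(X)=\operatorname{Aut}^0(X,L)$. By Lemma 2, the Main Theorem follows once we show that $\mathcal R(L)$ is finitely generated.

### 4.1. The quotient surface

Write $\mathbb C(X)=\mathbb C(Y)(z)$, where $\mathbb C(Y)=\mathbb C(X)^U$ and $Dz=1$. The surface $Y$ is rational, since $X$ is rationally connected.

Consider the valuations in $\Sigma$ together with those of the prime divisors on $X$. By Lemma 7, we can choose $Y$ smooth and projective so that each of them restricts either trivially, or to $e\operatorname{ord}_C$ with $C\subset Y$ a curve and $e\geqslant1$. Call these curves *relevant*. All but finitely many curves are relevant.

**Lemma 8.** *One can choose $Y$ with $-K_Y$ big. Then $R^1g_*\mathcal O_Y=0$ for every contraction $g\colon Y\to Y'$.*

*Proof.* Invariant sections of multiples of an ample divisor generate $\mathbb C(Y)$. The invariant sections of $kL$ are thus the sections of $kP$, for a big $\mathbb Q$-divisor $P$ on $Y$, with arbitrary poles along the irrelevant curves. They form a space of dimension $O(k^2)$.

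So the irrelevant curves form a negative definite configuration. Otherwise they would support a non-zero nef effective divisor $\Gamma$, and $\operatorname{vol}(P+c\Gamma)$ would be unbounded in $c$. Contracting $(-1)$-curves, we may assume that $K_Y$ is non-negative on them. By the negativity lemma, it now suffices to find a birational system of anti-pluricanonical forms that are regular along the relevant curves.

Let $S$ be the divisor over $X$ formed by the points at infinity of general orbits. Then $-K_X\cdot\gamma=A(S)+1$. For a section $s$ of a line bundle $N$, let $a(s)$ be the largest $a$ with $D^as\ne0$. Then $a(s)=N\cdot\gamma-\operatorname{ord}_S(s)$. Since $\operatorname{ord}_S(\Delta)<A(S)$, there are an ample $H$, which is a small multiple of $-k_0(K_X+\Delta)$, and a section $s_0\in H^0(-k_0K_X-H)$ with $a(s_0)\geqslant k_0$.

Take $s=s_0^is'$ with $0\neq s'\in H^0(iH)^U$. Put $k=ik_0$ and $a=a(s)\geqslant k$. Fix a rational $2$-form $\omega$ on $Y$, and write
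$$D^as=f\,(dz\wedge\omega)^{-k},\qquad f\in\mathbb C(Y).$$
Let $v$ restrict to $e\operatorname{ord}_C$ as above, and let $r=\inf_gv(Dg/g)$ be the order of $D$ as a logarithmic vector field. Then $v(D^as)\geqslant v(s)+ar$. Contraction with $D$ sends $dz\wedge\omega$ to $\omega$ and raises the logarithmic order by $r$. The logarithmic order of $\omega$ at $v$ is at least $e(\operatorname{ord}_C\omega+1)$. Therefore
$$e\operatorname{ord}_C(f\omega^{-k})\geqslant v(s)+(a-k)r-kA(v)+k.$$

For a prime divisor on $X$, which is necessarily invariant, $r\geqslant0$ and $A(v)=1$. For $v\in\Sigma$ we have $r\geqslant2$, because $t^{-2}D$ acts on $\mathcal T$. Also $h(s)\geqslant-a$, so $t^as$ is a section of $-kK$ on $\mathcal T$, and $v(s)\geqslant kA(v)-a$. In both cases the right-hand side is non-negative. Varying $s'$ for large $i$ shows that $-K_Y$ is big.

If $g$ is birational, then $H^2(Y',\mathcal O)=H^0(Y',K_{Y'})^*=0$, and the Leray spectral sequence gives the last assertion. Otherwise $g$ is constant or has rational general fibre, and the assertion is clear. ∎

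Consider the normal ring
$$\mathcal B=\bigoplus_{k,j,\lambda}t^{-\lambda}\big\{s\in H^0(kL+jK_X)^U: v(s)+k\varphi_0(v)+jA(v)\geqslant\lambda\ \text{for all }v\in\Sigma\big\},$$
where $\lambda\in\mathbb Z$, $0\leqslant j\leqslant\varepsilon_0k$ with $\varepsilon_0$ rational, and $jK_X$ is Cartier. It is a multi-section ring, over a rational polyhedral cone, on the complement of the irrelevant curves in $Y$. By Lemma 8 and [TVV], it is finitely generated.

Call $j/k$ the *slope*, and let $\mathcal B(x)$ be the $\mathbb C[t]$-subalgebra of slope $x$. For general $\varepsilon$, Lemma 7 shows that elements of $\mathcal B$ are $U$-invariant sections on $\mathcal T$. In divisible degrees,
$$\mathcal B(\varepsilon)/(t)=\bigoplus_kH^0(X_0,k\mathcal L_\varepsilon)^U.\tag{3}$$

Choose homogeneous generators of $\mathcal B$ over $\mathbb C[t]$. Fix a general $\varepsilon$ smaller than all their positive slopes, and put $\mathcal X=\mathcal X_\varepsilon$. Every monomial of slope $\varepsilon$ contains a generator of slope zero. By (3):

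$(\ast)$ *The $G$-translates of the generators of slope zero have no common zero on $X_0$.*

So $\mathcal L$ is nef over $\mathbb A^2$, and $\mathcal L|_{X_0}$ defines a $G$-equivariant contraction $f\colon X_0\to\overline X_0$, for which $K$ is relatively ample.

### 4.2. The contraction of the central fibre

The next lemma follows the perturbation argument of [LWX], and we apply it in the manner of Odaka [Od].

Let $\mathfrak a$ be a $G$-invariant ideal on $\overline X_0$, and put $\bar S=-3K_X\cdot L^2/L^3$. Let $V$ be a component of the normalisation of the semi-log canonical scheme $X_0$, with its conductor as boundary. If $\mathfrak a$ vanishes on $V$, put $m_V=-(3\mathcal L^2\cdot K+\bar S\mathcal L^3)|_V$. Otherwise, write $\mathfrak a=\mathcal O(-Z)$ on a log resolution of $V$, and put
$$m_V(x)=3(\mathcal L-xZ)^2\cdot\Big(K+\sum_{E\subset Z}A_V(E)E\Big)-3\mathcal L^2\cdot K+\bar S\big((\mathcal L-xZ)^3-\mathcal L^3\big).$$
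Here $A_V$ is the log discrepancy of the pair.

**Lemma 9.** *For small rational $c>0$, one has $\int_0^c\sum_Vm_V(x)\,dx\geqslant0$.*

*Proof.* Take the deformation to the normal cone of $\mathfrak a\mathcal O_{X_0}$ with parameter $c$. Make a base change and normalise along the central fibre, so that this fibre becomes generically reduced. The Donaldson–Futaki invariant is then a positive multiple of the sum of the unnormalised logarithmic functionals $M^{\rm NA}$ of the components $V$ [BHJ]. By the intersection formula for $M^{\rm NA}$, it is a positive multiple of our integral.

This configuration is $T$-equivariant. It is nef for $\mathcal L$ and ample for $\mathcal L_x$, $0<x\leqslant\varepsilon$. Use two such values of $x$ to embed it, and $\mathcal T$, in a product of projective spaces. They are induced by commuting cocharacters $\xi$ and $\tau$, respectively. For $q\gg0$, the cocharacter $q\tau+\xi$ degenerates $X$ directly to the new central fibre.

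Linear combinations of the two polarisations give an extension of each $L_x$, which is nef for $x=0$. The Futaki invariant is additive in the cocharacter, and that of $\tau$ is zero. So the normalisation is a nef test configuration for $(X,L)$ whose invariant is at most a positive multiple of the integral. By K-semistability and continuity, this invariant is non-negative. ∎

**Lemma 10.** *No component of $X_0$ maps onto a surface.*

*Proof.* Otherwise, let $\mathfrak a$ be the ideal of the union $\Gamma$ of all such surfaces. On the corresponding components, $\mathcal L^3=0$ and $\mathcal L^2\cdot K>0$, so $m_V<0$. Components with smaller image have $m_V(0)=0$.

On the remaining components, $m_V(0)=3\sum A_V(E)\,\mathcal L^2\cdot E$. Only divisors on $V$ dominating a component of $\Gamma$ contribute. As $f$ has connected fibres, these lie in the conductor, so $A_V(E)=0$. This contradicts Lemma 9. ∎

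Thus the positive-dimensional fibres of $f$ lie over $G$-fixed points and over finitely many orbits $O\simeq\mathbb P^1$.

**Lemma 11.** *Over such an orbit $O$, the fibres of $f$ are one-dimensional and $R^1f_*\mathcal O_{X_0}=0$.*

*Proof.* By $(\ast)$, some generator $\sigma$ of slope zero is non-zero on $O$. Its $T$-weight is positive. Applying the lowering operator to $\sigma$ and dividing by $\sigma$ gives a function on which $U$ acts by translation. Its zero sets are $T$-invariant surfaces $\Pi$ and $\overline\Pi$, the latter affine, with
$$X_0\cap\{\sigma\ne0\}=U\times\Pi,\qquad\overline X_0\cap\{\sigma\neq0\}=U\times\overline\Pi.$$
Let $p=O\cap\overline\Pi$. Equivariant log resolutions of the components $V$ with three-dimensional image give a smooth surface $\widetilde\Pi$ over a neighbourhood of $p$. Let $\mathcal E$ be its reduced fibre over $p$, which we take to be a divisor. Let $\widetilde D$ be the non-contracted part of the conductor. Write
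$$K_{\widetilde\Pi}+\widetilde D+\mathcal E\equiv\sum_{E\subset\mathcal E}a_EE\quad\text{over }\overline\Pi.$$

*Step 1: all $a_E$ are non-negative.* For $\mathfrak a$ cosupported on $O$, the integrand in Lemma 9 vanishes at $x=0$. Its linear term gives
$$-Z\cdot(K_{\widetilde\Pi}+\widetilde D+\mathcal E)\geqslant0.\tag{4}$$
Let $Z_1$ be a sufficiently divisible anti-ample divisor supported on $\mathcal E$. It is cut out by a $G$-invariant ideal $\mathfrak q$ on the normalisation of $\overline X_0$. We may assume that the conductor ideal $\mathfrak c$ of $\overline X_0$ pulls back to $\mathcal O(-\widetilde D-Z_0)$.

Take $\mathfrak a=\mathfrak c\mathfrak q^i+\mathcal I_O^j$ with $j\gg i$. Its pullback is $\mathcal O(-Z_0-iZ_1)$ times monomial ideals at the points of $\widetilde D\cap\mathcal E$. Resolving these is crepant for $K_{\widetilde\Pi}+\widetilde D+\mathcal E$, so (4) holds for $Z_0+iZ_1$. Letting $i\to\infty$, it holds for $Z_1$. As $Z_1$ is arbitrary, the claim follows.

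*Step 2: the fibres are curves.* Since $K$ is $f$-ample, the negativity lemma gives $a_E<A_V(E)$ for each divisor on $V$ contracted to $O$. So no component of the conductor on these $V$ is contracted to $O$. As $X_0$ is connected in codimension one, no component of $X_0$ maps to $O$. This applies to all such orbits, and $\sigma$ vanishes at $G$-fixed points. Hence all fibres of $\Pi\to\overline\Pi$ have dimension at most one.

*Step 3: $T$ acts trivially on $(R^1f_*\mathcal O_\Pi)_p$.* The double curve of $\Pi$ is finite over $\overline\Pi$ near $p$. By the conductor sequence and the Leray spectral sequence, our module is therefore a subquotient of $H^1(\widetilde\Pi,\mathcal O(-\widetilde D))$.

By local duality and Grauert–Riemenschneider vanishing, the latter is dual to
$$H^0(\widetilde\Pi\setminus\mathcal E,K_{\widetilde\Pi}+\widetilde D)\big/H^0(\widetilde\Pi,K_{\widetilde\Pi}+\widetilde D).$$
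By Step 1 and the negativity lemma, these forms have at most simple poles along $\mathcal E$. So the quotient embeds in a space of logarithmic $1$-forms on the components of $\mathcal E$. A connected group acts trivially on such forms.

*Step 4: $H^1(\Pi,\mathcal O)^T=0$.* By the choice of $\varepsilon$, there is a birational morphism $\operatorname{Proj}\mathcal B(\varepsilon)\to\operatorname{Proj}\mathcal B(0)$. Let $\mathcal V$ be the preimage of the affine set $\{\sigma\ne0\}$. It is a normal threefold with a $T$-action.

We claim that $\mathcal V\cap\{t=0\}\simeq\Pi$. Since $\mathcal L$ is nef, (3) holds on $X_0$ for all slopes in $(0,\varepsilon]$. Invariant sections generate a multiple of $\mathcal L_\varepsilon$ on $U\times\Pi$, and they extend to $X_0$ after multiplication by a power of $\sigma$. So $U\times\Pi$ is covered by the affine sets $\{\sigma b\ne0\}$, with $b$ a generator of positive slope. By (3), their $U$-quotients are the charts of $\mathcal V\cap\{t=0\}$. This proves the claim.

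By Step 2, $\mathcal V$ is projective over an affine variety with fibres of dimension at most one. So $H^1(\mathcal V,\mathcal O)$ surjects onto $H^1(\Pi,\mathcal O)$. It also injects into $H^1(\widetilde{\mathcal V},\mathcal O)$, where $\widetilde{\mathcal V}$ is an equivariant resolution.

The elements of $\mathcal B$ with degree proportional to that of $\sigma$ form the section ring of a $\mathbb Q$-divisor on $Y$. This defines a contraction $g\colon Y\to Y'$, and $\operatorname{Spec}\mathcal O(\mathcal V)^T$ is the affine open set $Y'_\sigma$. A generic GIT quotient $Q=\widetilde{\mathcal V}/\!/T$ has quotient singularities, is projective over $Y'_\sigma$, and is birational to $Y$. By [Tel, HL] and Lemma 8,
$$H^1(\widetilde{\mathcal V},\mathcal O)^T=H^1(Q,\mathcal O)=H^1(g^{-1}(Y'_\sigma),\mathcal O)=0.$$
Steps 3 and 4 together give the required vanishing. ∎

### 4.3. Proof of the Main Theorem

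Compactify $\mathcal X$ projectively over $\mathbb P^2$ so that $\mathcal L$ is ample over $\mathbb P^2\setminus0$. Add a large multiple of a line to $\mathcal L$. The result is nef, and its null locus is the union of the positive-dimensional fibres of $f$. Let $Z$ be a connected component of the subscheme given by [Bir].

Suppose that $f(Z)$ consists of $G$-fixed points. At each of them, some generator of slope zero is non-zero by $(\ast)$, and it must have weight $\lambda=0$. Such a generator lies in $H^0(X,kL)^U=\mathcal R(L)_k^G$, so it is a section on all of $\mathcal X$. Hence $\mathcal L|_Z$ is semiample.

Otherwise, $f(Z)$ is an orbit $O\simeq\mathbb P^1$. Filter $\mathcal O_Z$ by the powers of the ideal of $0\in\mathbb A^2$. The graded pieces are quotients of sums of copies of $\mathcal O_{X_0}$. By Lemma 11 they have no higher direct images under $f$, so their twists by $k\mathcal L$ have no $H^1$ for large divisible $k$. Thus sections lift from $Z\cap X_0$ to $Z$, and $\mathcal L|_Z$ is again semiample.

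Therefore $\mathcal L$ is semiample, and $\mathcal R(L)$ is finitely generated. Lemma 2 completes the proof. ∎

## 5. A K-polystable threefold with non-reductive automorphism group

In this section we prove Theorem 1(b). Only the notation of §2.1 is retained.

### 5.1. Construction

Let $C$ be a curve of genus $5$, with distinct points $p_1,\dots,p_8$. Let $M$ be a line bundle of degree $5$, and let $\eta$ be a non-torsion line bundle of degree $0$. Choose a non-split extension
$$0\to\mathcal O\to\mathcal E'\to M\to0,$$
and put $\mathcal E=\mathcal E'\oplus M$. All quotient bundles of $\mathcal E'$ have positive degree, so $H=\mathcal O(1)$ is ample on $\mathbb P(\mathcal E)=\operatorname{Proj}\operatorname{Sym}\mathcal E$.

The subbundle $\mathcal O$ gives a section $x_0$ of $H$, whose zero set is $C\times\mathbb P^1$. Let $X$ be the blow-up of $\mathbb P(\mathcal E)$ along the eight lines $\{p_i\}\times\mathbb P^1$, with exceptional divisors $E_i$. Put
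$$L=H-\tfrac12\sum E_i+\eta.$$

**Lemma 12.** *The divisor $L$ is ample, and $\operatorname{Aut}^0(X)\simeq\mathbb G_a\rtimes\mathbb G_m$.*

*Proof.* The strict transform $S\sim H-\sum E_i$ of $\{x_0=0\}$ is isomorphic to $C\times\mathbb P^1$. The divisor $H-e\sum E_i=(1-e)H+eS$ has bidegree $(5-8e,1)$ on it. So this divisor is nef for $0\leqslant e\leqslant\frac58$. It is ample for small $e>0$, hence also for $e=\frac12$.

The group $\operatorname{Aut}^0(X)$ is the identity component of the stabiliser of the eight lines in $\operatorname{Aut}(\mathcal E)/\mathbb G_m$. As $\deg M<8$, this stabiliser preserves $\mathcal O\subset\mathcal E$. Since the extension is non-split, $\operatorname{Hom}(M,\mathcal E')=0$, and endomorphisms of $\mathcal E'$ preserving $\mathcal O$ are scalar. So an element consists of scalars on the two summands, together with a multiple of the quotient map $\mathcal E'\to M$. ∎

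Consider the flag $\mathcal E_0=\mathcal O\subset\mathcal E_1=\mathcal O\oplus M\subset\mathcal E_2=\mathcal E$. Choose an adapted basis $x_0,x_1,x_2$ over $\mathbf K=\mathbb C(C)$. For a form $s\in\mathbf K[x]$ of degree $k$, let $\nu(s)=u=(u_0,u_1,u_2)$ be its leading exponent in the lexicographic order with $x_2>x_1>x_0$. Put $m=u_1+u_2$.

For even $k$, the leading coefficients of sections of $kL$ with exponent $u$ span a subspace $V_u\subset H^0(C,M_u)$, where
$$M_u=M^m\otimes\eta^k\big(-(m-\tfrac k2)_+\textstyle\sum p_i\big),\qquad\psi(u):=\deg M_u=5m-8(m-\tfrac k2)_+\geqslant m.$$
We have $\sum\dim V_u=h^0(kL)\geqslant\sum\chi(M_u)$, and $\sum h^1(M_u)=O(1)$. So the $V_u$ have total codimension $O(1)$ in each degree.

Let $P$ be the triangle $\{u\geqslant0,\ u_0+u_1+u_2=1\}$. We use the lattice measures on $P$ and $\partial P$. Then $h^0(kL)=a_0k^3+a_1k^2+O(k)$ with
$$a_1=\tfrac12\int_{\partial P}\psi-4\int_P1=0.$$
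So a test configuration of total weight $w(k)=b_0k^4+b_1k^3+O(k^2)$ has $\mathrm{DF}=-b_1$, up to a positive factor.

### 5.2. K-semistability

Fix a normal test configuration. Shift its filtration $F$ so that $k\leqslant F\leqslant Bk$. We estimate $b_1$ by Donaldson's toric functional [Don], using the concave transform of [BC]. Affine concave transforms are also the starting point of the classification in [Liu].

**Lemma 13.** *One has $b_1\leqslant0$. If $b_1=0$, there is $\alpha=(\alpha_0,\alpha_1,\alpha_2)$ such that the defect*
$$\delta(s)=\alpha\cdot\nu(s)-F(s)$$
*is always a non-negative integer. Moreover, its sum over a basis of $H^0(kL)$ adapted to both $F$ and $\nu$ is $O(k^2)$.*

*Proof.* *Step 1: counting on the curve.* Let $V_u^\lambda\subset V_u$ be spanned by the leading coefficients of sections with $F\geqslant\lambda$. Fix a very general $p\in C$. Let $\mathbf B$ be the Okounkov body of the semigroup of triples $(u,\lambda,\operatorname{ord}_pg)$ with $\lambda\geqslant0$ and $0\ne g\in V_u^\lambda$. Then $b_0=\operatorname{vol}\mathbf B$ by [LM], and
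$$\mathbf B=\{(u,\lambda,y): u\in P,\ 0\leqslant\lambda\leqslant\gamma(u),\ 0\leqslant y\leqslant d(u,\lambda)\}.$$
Here $\gamma$ and $d$ are concave, $d$ is non-increasing in $\lambda$, and $d(u,0)=\psi(u)$. Let $\Phi(u)\leqslant\psi(u)\gamma(u)$ be the area of the slice over $u$. The functions $\gamma$ and $\sqrt\Phi$ are concave and upper semicontinuous on a polygon, hence continuous.

Let $e$ be the degree of the moving part of $V_u^\lambda\neq0$. Multiply its $i$-th power by a fixed birational system $V_{u'}$. The $j$-th power of the result has dimension at least $ije-O(1)$, so it contains an element vanishing to order at least $ije-O(1)$ at $p$. Letting $j\to\infty$ and then $i\to\infty$ gives $e\leqslant kd(u/k,\lambda/k)$.

By Riemann–Roch, $\dim V_u^\lambda\leqslant\max(kd-4,5)$. By concavity, for given $u$ the inequality $kd<9$ holds for only $O(k/(m+1))$ values of $\lambda$. Summing over $\lambda\geqslant1$, we get
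$$w(k)\leqslant\sum_u\big(k^2\Phi(u/k)-4k\gamma(u/k)\big)+O(k^2).\tag{5}$$

*Step 2: summing over the triangle.* We claim that
$$\sum_u\Phi(u/k)\leqslant k^2\int_P\Phi+\frac k2\int_{\partial P}\Phi+o(k).$$
Let $\Phi_k$ be the linear interpolation of $\Phi$ on the standard subdivision of $P$ into $k^2$ triangles. The claim holds with $\int_P\Phi_k$ in place of $\int_P\Phi$. On compact subsets of the interior, $k(\Phi_k-\Phi)\to0$ boundedly and almost everywhere.

On each small triangle the minimum of $\Phi$ is at a vertex. So $\Phi_k-\Phi$ is at most the sum of the absolute increments of $\Phi$ along the edges. Add these increments along lattice lines in the $\rho$-neighbourhood of $\partial P$, using that $\Phi$ is unimodal on lines. The $O(\rho k)$ lines parallel and close to a side contribute $O(1)$ each. Each other line contributes an amount that tends uniformly to zero with $\rho$, by continuity. Letting $\rho\to0$ proves the claim. By (5),
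$$b_1\leqslant\frac12\int_{\partial P}\Phi-4\int_P\gamma\leqslant\frac12\int_{\partial P}\psi\gamma-4\int_P\gamma.$$

*Step 3: the sign.* Let $\bar\gamma(m)$ be the average of $\gamma$ on the segment $u_1+u_2=m$. It is concave, and it is at least the average of the values at the two endpoints of the segment. Put
$$\Theta(m)=\tfrac16\big(m^3-(2m-1)_+^3\big).$$
Then $\Theta''=\psi-4m$, $\Theta(0)=\Theta'(0)=\Theta(1)=0$, $\Theta'(1)=-\frac12$, and $\Theta>0$ on $(0,1)$. Hence
$$b_1\leqslant\frac12\bar\gamma(1)+\int_0^1(\psi-4m)\bar\gamma\,dm=\int_0^1\Theta\,\bar\gamma''\leqslant0.$$

*Step 4: equality.* If $b_1=0$, then $\gamma$ is affine on each segment and $\bar\gamma$ is affine. So $\gamma$ is affine on the sides $u_1=0$ and $u_2=0$, and therefore $\gamma(u)=\alpha\cdot u$. Also $d(u,\gamma(u))=\psi(u)$ on $\partial P$, and hence on $P$, by concavity along the segments. Thus $\delta\geqslant0$ and $b_0=\int\psi\gamma$.

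It follows that the total defect $\sum(\alpha\cdot u)\dim V_u-w(k)$ is $O(k^2)$. If some $\alpha\cdot u$ were not an integer, the fractional parts alone would contribute at least $ck^3$, with $c>0$, for infinitely many $k$. So $\delta$ is integral. ∎

Hence $(X,L)$ is K-semistable.

### 5.3. The case of equality

Suppose that $\mathrm{DF}=0$. Then the central fibre is reduced. On a smooth model that also dominates $X\times\mathbb A^1$, we have
$$F(s)=\min_E\big(v_E(s)+k\varphi_F(v_E)\big).$$
Let $F_{\mathbf K}$ be the same minimum, taken only over the $v_E$ that are trivial on $\mathbf K$. It is defined on all of $\mathbf K[x]$. Its integer part is the filtration of the induced normal semiample test configuration of $\mathbb P^2_{\mathbf K}$.

**Lemma 14.** *One has $F=F_{\mathbf K}$ on $R(L)$. Moreover, $F_{\mathbf K}$ is monomial with weights $\alpha_0,\alpha_1,\alpha_2$ in a basis $y_0,y_1,y_2$ adapted to the flag $\mathcal E_\bullet$.*

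*Proof.* We first show that for each $p\in C$ there is a section $\sigma$ of defect zero that vanishes on the fibre over $p$. Pull the test configuration back by a connected cyclic étale cover $C'\to C$ of degree $q$. Lemma 13 applies to the result, with $\psi$ and the constant $4$ multiplied by $q$. The vector $\alpha$ is unchanged, because $\gamma$ can only increase while $b_0$ is multiplied by $q$.

The sections vanishing on one fibre over $p$ form a subspace of codimension $\binom{k+2}2$. So an adapted basis of this subspace has total defect at most $Bk\binom{k+2}2+O_q(k^2)$. Its dimension is $qa_0k^3+O_q(k^2)$. For large $q$ and $k$, it therefore contains a section of defect zero. Take for $\sigma$ the product of its Galois conjugates.

Choose $p$ different from the centres of the $v_E$ on $C$, and let $s\in\mathbf K[x]$ be a form. Take $g\in\mathbf K^*$ that is regular away from $p$ and vanishes to high order at these centres and wherever else is needed to make $sg$ a section away from $p$. For large $i$, we have $sg\sigma^i\in R(L)$ and
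$$F(sg\sigma^i)\geqslant F_{\mathbf K}(s)+iF(\sigma).$$
Since defects are non-negative, $F_{\mathbf K}(s)\leqslant\alpha\cdot\nu(s)$.

Put $\delta_u=\alpha\cdot u-\max_{\nu(s)=u}\lfloor F_{\mathbf K}(s)\rfloor$. Then $0\leqslant\delta_u=O(k)$ and $\sum\delta_u\dim V_u=O(k^2)$, while $\dim V_u\geqslant m-O(1)$. Splitting the sum at $m=k^{1/3}$ gives $\sum\delta_u=O(k^{5/3})$.

So the test configuration of $\mathbb P^2_{\mathbf K}$ has the same two leading weight coefficients as a product, and its invariant is zero. As $\mathbb P^2$ is K-polystable [Ber], $F_{\mathbf K}$ is induced by a weighted flag of linear forms over $\overline{\mathbf K}$. This flag descends to $\mathbf K$. Choose a basis $y_0,y_1,y_2$ adapted to it and to $\mathcal E_\bullet$. The weights are the $\alpha_i$, by the bound on $\sum\delta_u$.

Finally, $F\leqslant F_{\mathbf K}\leqslant\alpha\cdot\nu$ on $R(L)$, so the total weights of $F$ and $F_{\mathbf K}$ differ by $O(k^2)$. Suppose that $F(s)<F_{\mathbf K}(s)$ for some $s$. Since $\operatorname{gr}_FR(L)$ is reduced and equidimensional, the multiples of $s$ supply a positive proportion of an $F$-adapted basis. The total weights then differ by at least $ck^3$, a contradiction. ∎

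Extend the weighted flag to a filtration $\mathcal F$ of $\mathcal E$ by subbundles, and put $\mathcal G=\operatorname{gr}_{\mathcal F}\mathcal E$.

**Lemma 15.** *Near every point of $C$, there is a frame adapted to both $\mathcal F$ and $\mathcal E_\bullet$.*

*Proof.* Let $\mathcal G_i\subset\mathcal G$ be the subbundle generically spanned by the initial forms of $y_0,\ldots,y_i$. Using $y_i$, write
$$\mathcal G_i/\mathcal G_{i-1}=(\mathcal E_i/\mathcal E_{i-1})(-\Delta_i).$$
Taking determinants gives $\sum\Delta_i=0$. Fix $p\in C$ with local parameter $z$, and put $c_i=\operatorname{ord}_p\Delta_i$.

Let $s$ be a section with defect zero and exponent $u$. Its $F$-initial form is a regular section of $\operatorname{Sym}^k\mathcal G\otimes\eta^k$ with the same leading term. So the leading coefficient, as a section of $M^m\otimes\eta^k$, has order at least $c\cdot u$ at $p$.

If $p$ is one of the eight marked points, the initial form also lies in $(z,y)^{k/2}$, where $y$ is the initial form of $x_0|_p$. The order is then at least $c\cdot u+(\frac k2-u_j)_+$, where $j$ is least with $y\in\mathcal G_j|_p$.

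By Lemma 13, these leading coefficients span subspaces of total codimension $O(k^2)$ in the spaces $H^0(M_u)$. Hence, on all of $P$,
$$c\cdot u\leqslant0,\qquad\text{respectively}\qquad c\cdot u+(\tfrac12-u_j)_+\leqslant(\tfrac12-u_0)_+.$$
In each inequality the two sides have the same integral. So they are equal, and $c=0$.

Thus all $\Delta_i$ vanish. The equality $\Delta_0=0$ says that $\mathcal E_0$ maps to a subbundle of its graded piece in $\mathcal G$. Passing to $\mathcal E/\mathcal E_0$ and repeating gives the frame. ∎

*Proof of Theorem 1(b).* By Lemma 15, the flag $\mathcal E_\bullet$ induces on $\mathcal G$ the quotients $\mathcal O,M,M$, in weights $\alpha_0,\alpha_1,\alpha_2$. There are three cases.

*Suppose that $\alpha_0<\alpha_2$.* Then $\mathcal F^{\alpha_2}$ maps isomorphically onto either $\mathcal E/\mathcal E_1=M$ or $\mathcal E/\mathcal E_0=M\oplus M$. In both cases $\mathcal E\to\mathcal E/\mathcal E_1$ has a section. This splits the extension $\mathcal E'$, which is impossible.

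*Suppose that $\alpha_0>\alpha_2$.* The piece of $\mathcal G$ of weight $\alpha_0$ is $\mathcal O$ or $\mathcal O\oplus M$. So $\mathcal G=\mathcal G_0\oplus\mathcal Q$ with $\mathcal G_0=\mathcal O$. We have
$$\operatorname{gr}_FR(L)\subset\bigoplus_kH^0(C,\operatorname{Sym}^k\mathcal G\otimes\eta^k).$$
As $H^0(C,\eta^k)=0$ for $k>0$, every element of positive degree lies in the ideal generated by $\mathcal Q$. The ring $\operatorname{gr}_FR(L)$ is finitely generated. So there is $c>0$ such that its part of degree $k$ lies in the $\lceil ck\rceil$-th power of this ideal. Then every section with $m<ck$ has positive defect, contradicting Lemma 13.

*Suppose that $\alpha_0=\alpha_2$.* If $\alpha_1>\alpha_0$, then $\mathcal F^{\alpha_1}$ is a complement to $\mathcal E'$. If $\alpha_1<\alpha_0$, then $\mathcal F^{\alpha_0}$ contains $\mathcal O$ and is a complement to the summand $M$. If $\alpha_1=\alpha_0$, the flag is trivial. In each case $\mathcal F$ is split by a $\mathbb G_m$-action on $\mathcal E$ that preserves $\mathcal O$. This action lifts to $X$, and by Lemma 14 it induces $F$, up to a shift. So the test configuration is a product.

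Thus $(X,L)$ is K-polystable, while its automorphism group is not reductive by Lemma 12. ∎
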